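\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\calB}{\mathcal{B}}
\DeclareMathOperator{\tr}{tr}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\title[Whitham flows and floating bodies]{Whitham flows and Ulam's floating body problem in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study plane convex bodies which float in equilibrium in every position. By opening double points along a Whitham flow we construct, for a residual set of densities, such bodies of every finite spectral genus and of infinite genus, among them bodies without any symmetry. We also prove that the perimetral densities at which only the disc floats form a set which is nowhere dense but not a null set.
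\end{abstract}
\maketitle

\section{Introduction}
In the 1930s Stanis{\l}aw Ulam asked, as Problem~19 of the Scottish Book~\cite{Ma}, whether a homogeneous solid which floats in equilibrium in every position must be a ball. For a long log this becomes a question about its cross section, a convex body $K\subset\C$. We scale $K$ to perimeter $2\pi$ and parametrise its boundary $\Gamma$ counterclockwise by arc length. By a theorem of Auerbach~\cite{Au} (see also~\cite{BMO,We1}), floating in every position amounts to
\begin{equation}\label{eq:ulam}
|\Gamma(t+T)-\Gamma(t)|=2\ell\qquad\text{for all }t
\end{equation}
with constants $T\in(0,2\pi)$ and $\ell>0$. We take~\eqref{eq:ulam} as the definition of a \emph{floating body}. The chords are the waterlines. They cut off a constant fraction $\delta$ of the area, the \emph{density}, and the fraction $\rho=T/2\pi$ of the boundary, the \emph{perimetral density}. The curves $\Gamma$ are also known as Zindler curves or bicycle curves.

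For $\rho=\frac12$ Auerbach found an infinite-dimensional family of solutions, and at density $\frac12$ Ryabogin~\cite{Ry} answered Ulam's question negatively in all higher dimensions. Much less is known at other densities. The disc is the only floating body for $\rho=\frac13,\frac14,\frac15,\frac25$ \cite{BMO,Ta}, and the same has been announced for $\rho=\frac16$ \cite{AKZ}. It has infinitesimal deformations at the roots of $n\tan\pi\rho=\tan n\pi\rho$, and Wegner~\cite{We1,We2} integrated them to curves with dihedral symmetry given by elliptic functions (see also~\cite{Va}). Bor, Levi, Perline and Tabachnikov~\cite{BLPT} interpreted~\eqref{eq:ulam} as invariance under a Darboux transformation, and showed that Wegner's curves are solitons of the planar filament equation of spectral genus one. To our knowledge they are the only non-circular convex examples known with $\rho\ne\frac12$. This leaves two problems (compare~\cite{Ta,BLPT,BBT}). Do Wegner's curves, or at least the curves of finite spectral genus, account for all floating bodies with $\rho\neq\frac12$? And at which densities is the disc the only floating body?

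We answer the first question negatively. Floating bodies of every finite genus exist for an open dense set of densities, and floating bodies of infinite genus for a residual set. On the second question we show that the set of perimetral densities at which only the disc floats is nowhere dense, and yet has Lebesgue density one at $\rho=0$.

Our construction rests on an idea of Hauswirth, Kilian and Schmidt~\cite{HKS}. Near colliding branch points they write an Abelian integral as a holomorphic multiple of the square root which defines the spectral curve. A singular point of the Whitham flow then lies in a smooth family of spectral data of higher arithmetic genus. We apply this to two integrals simultaneously. The resulting flow meets double points at a dense set of times, and at these times it can be continued to the next genus. Raising the genus by a small handle is familiar from constant mean curvature tori~\cite{EKT,Ja,CS} and from vortex filaments~\cite{CI}.

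\subsection{Outline of Paper}
In Section~\ref{sec:bodies} we introduce the spectral curve of a convex body and the curves of finite type. Section~\ref{sec:data} describes spectral data which yield floating bodies (Theorem~\ref{thm:data}). In Section~\ref{sec:whitham} we derive the Whitham equation of these data and open double points (Theorem~\ref{thm:open}). The last two sections contain the main results. Theorem~\ref{thm:main} in Section~\ref{sec:genus} provides floating bodies of every genus, and Theorem~\ref{thm:rigid} in Section~\ref{sec:rigid} shows that at most small perimetral densities only the disc floats.

\section{Floating bodies and their spectral curves}\label{sec:bodies}
\subsection{Chords of constant length}
We write $\partial_t\Gamma=e^{i\varphi}$ with a nondecreasing function $\varphi$, and $\kappa=\partial_t\varphi$ for the curvature. The arc between $t_0<t_1$ and its chord enclose the area
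\[
A(t_0,t_1)=\tfrac12\iint_{t_0<u<v<t_1}\sin\big(\varphi(v)-\varphi(u)\big)\,du\,dv .
\]
Suppose that~\eqref{eq:ulam} holds, and write $\Gamma(t+\frac T2)-\Gamma(t-\frac T2)=2\ell e^{i\theta(t)}$ with a Lipschitz function $\theta$. By convexity we may choose $\theta$ such that the angles $\varphi(t+\frac T2)-\theta(t)$ and $\theta(t)-\varphi(t-\frac T2)$ lie in $[0,\pi]$. Differentiating the chord shows that almost everywhere both angles have the same cosine. So they have a common value $\alpha$, and $\ell\,\partial_t\theta=\sin\alpha$. In particular
\begin{equation}\label{eq:theta}
2\theta(t)=\varphi(t-\tfrac T2)+\varphi(t+\tfrac T2).
\end{equation}
Both summands are monotone, so $\varphi$ is Lipschitz, and
\begin{align}\label{eq:delay}
\kappa(t-\tfrac T2)+\kappa(t+\tfrac T2)&=\frac2\ell\sin\alpha(t),&\alpha(t)&=\frac12\int_{t-T/2}^{t+T/2}\kappa .
\end{align}
The sum of the two tangents is parallel to the chord. Hence $\delta=A(t,t+T)/A(0,2\pi)$ does not depend on $t$. Replacing $T$ by $2\pi-T$ replaces $(\rho,\delta)$ by $(1-\rho,1-\delta)$.

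\subsection{The spectral genus}
Let $e_1,e_2,e_3\in\mathfrak{su}(2)$ be the quaternion units with $e_1e_2=e_3$. We identify the plane with $\R e_1+\R e_2$. For $k\in\C$ we define $\Psi(t,t_0)$ by
\begin{align*}
\partial_t\Psi&=-U\Psi,&U&=\tfrac12(ke_1+\kappa e_3),&\Psi(t_0,t_0)&=1.
\end{align*}
With $R=\exp(\frac12\varphi e_3)$ the unit tangent is $\tau=Re_1R^{-1}$, and $\Phi(t,t_0)=R(t)\Psi(t,t_0)R(t_0)^{-1}$ solves $\partial_t\Phi=-\frac k2\tau\Phi$. Iterating this equation twice gives
\begin{equation}\label{eq:taylor}
\Phi(t_1,t_0)=1-\tfrac k2\big(\Gamma(t_1)-\Gamma(t_0)\big)+k^2\big(\text{scalar}-\tfrac12A(t_0,t_1)e_3\big)+O(k^3).
\end{equation}
Conjugation with $e_3$ changes the sign of $k$. So $\Delta=\tr\Psi(2\pi,0)$ is an entire function of $\lambda=k^2$. By~\eqref{eq:taylor} it is not constant for a convex body.

\begin{definition}
A convex body has spectral genus $g$ if $\Delta^2-4$ has exactly $2g+1$ roots of odd order in the $\lambda$-plane. It has infinite genus if there are infinitely many.
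\end{definition}

The disc has genus zero. The following lemma is a version of the integrability of periodic dressing chains~\cite{VS}.

\begin{lemma}\label{lem:rational}
A floating body with rational $\rho\ne\frac12$ does not have infinite genus.
\end{lemma}
\begin{proof}
Let $c(t)=\Gamma(t+T)-\Gamma(t)$ and $D=1-\frac k2c$. Equation~\eqref{eq:theta} says that $\tau(t+T)c(t)=c(t)\tau(t)$. Hence $\partial_tD=-\frac k2\big(\tau(t+T)D-D\tau(t)\big)$, and $D(t)$ intertwines the monodromies of $\Phi$ at $t$ and $t+T$. If $NT\in2\pi\Z$, then the polynomial $\Pi=D((N-1)T)\cdots D(T)D(0)$ commutes with $M=\Phi(2\pi,0)$.

At $k=i/\ell$ each $\frac12D$ is an orthogonal projection of rank one. Two consecutive projections have product zero only if the two chords are opposite, which is impossible for $T\ne\pi$. So $\Pi(i/\ell)$ has rank one, and $\Pi$ is not scalar. The traceless parts therefore satisfy $M^\circ=m(k)\Pi^\circ$ with a meromorphic function $m$, and $\Delta^2-4=-4m^2\det\Pi^\circ$.
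\end{proof}

\subsection{Curves of finite type}
Consider triples $(F,G,H)$ of real polynomials in $\lambda$, with $F$ monic of degree $g$, $\deg G<g$ and $\deg H\le g$. Let $\kappa$ be the coefficient of $\lambda^g$ in $H$. The equations
\begin{align}\label{eq:ode}
\partial_tF&=\kappa G,&\partial_tG&=H-\kappa F,&\partial_tH&=-\lambda G
\end{align}
define a polynomial vector field on the space of these triples. They say that $\zeta=kFe_1+kGe_2+He_3$ obeys $\partial_t\zeta=[\zeta,U]$, so that $\zeta(t)=\Psi(t,t_0)\zeta(t_0)\Psi(t,t_0)^{-1}$. They preserve the monic polynomial
\[
a=-\zeta^2=\lambda(F^2+G^2)+H^2
\]
of degree $2g+1$. For $g=1$ they reduce to the equation $\partial_t^2\kappa+\frac12\kappa^3+c_1\kappa+c_2=0$ of Wegner's curves.

The level set $\calZ(a)$ is compact, since $a$ bounds $F$, $G$ and $H$ on $[1,2]$. Thus all solutions are global and real analytic. The map $(F,G,H)\mapsto(F,-G,-H)$ preserves solutions and changes the sign of $\kappa$. We put
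\[
\calN_d(a)=\max\Big\{\|\kappa-1\|_{C^d[0,2\pi]}\ \Big|\ \text{solutions in }\calZ(a)\text{ with }\textstyle\int_0^{2\pi}\kappa\ge0\Big\}.
\]
For $a=\lambda+1$ we have $\calN_d(a)=0$.

\begin{lemma}\label{lem:level}
Let $a$ and $a_i$ be real monic polynomials of odd degree which are positive on $[0,\infty)$.
\begin{enumerate}
\item[(i)] $\calZ(a)$ contains a point with $G=0$, and only finitely many. If $a$ has simple roots, then $\calZ(a)$ is a manifold of dimension $g$ near such a point.
\item[(ii)] If $a_i\to a$, or if $a_i\to(\lambda-x)^2a$ with $x>0$, then $\limsup\calN_d(a_i)\le\calN_d(a)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $P(k)$ be the monic polynomial whose roots are those of $a(k^2)$ in the lower half-plane. These roots are symmetric under $k\mapsto-\bar k$, so $P=kF(k^2)+iH(k^2)$ with real $F$ and $H$. Then $(F,0,H)\in\calZ(a)$. Conversely, every point with $G=0$ gives one of the finitely many monic factors $kF+iH$ of $a(k^2)$. If $a$ has simple roots, then $\lambda F$ and $H$ are coprime. So the derivative of $a$ with respect to $(F,H)$ is invertible, and locally $\calZ(a)$ is a graph over $G$.

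(ii) Any sequence of points in $\calZ(a_i)$ has a convergent subsequence. The corresponding solutions converge with all derivatives on $[0,2\pi]$. In the second case the three limit polynomials vanish at $x$, because $x(F^2+G^2)+H^2$ does. Dividing them by $\lambda-x$ gives a solution in $\calZ(a)$ with the same $\kappa$.
\end{proof}

Near $k=\infty$ let $\nu=k^{2g+1}(1+O(k^{-2}))$ be the square root of $a(k^2)$. Then $\eta=\zeta/\nu=e_1+O(k^{-1})$ and $\eta^2=-1$. The matrix $S=\frac12(1-\eta e_1)=1+S_1k^{-1}+O(k^{-2})$ satisfies $\eta=Se_1S^{-1}$. Hence $Y=S(t)^{-1}\Psi(t,t_0)S(t_0)$ commutes with $e_1$, and so does
\[
-\partial_tY\,Y^{-1}=S^{-1}US+S^{-1}\partial_tS=\tfrac k2e_1+\tfrac12\big([e_1,S_1]+\kappa e_3\big)+O(k^{-1}).
\]
The middle term lies in the span of $e_2$ and $e_3$, and therefore vanishes. Integrating, we obtain for large $|k|$ and every $z\in\C$
\begin{equation}\label{eq:asymptotic}
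\Psi(t,t_0)\,e^{z\eta(t_0)}=S(t)\,e^{(z-\frac12(t-t_0)k)e_1}\big(1+O(k^{-1})\big)S(t_0)^{-1},
\end{equation}
where the error term commutes with $e_1$ and does not depend on $z$.

\section{Spectral data of floating bodies}\label{sec:data}
\subsection{Two Abelian integrals}
Our \emph{data} of genus $g$ are the $2g+3$ real numbers $T,\ell,x_0,x_1,y_1,\ldots,x_g,y_g$ with $\ell>0$ and $0<x_0<\ell^{-2}$. They define
\begin{align*}
a&=(\lambda+x_0)\prod_{j=1}^g\big((\lambda-x_j)^2+y_j\big),&\lambda_0&=-\ell^{-2}.
\end{align*}
We require that both roots of the $j$-th factor lie in the interior of a closed disc $O_j$. The discs are centred on the real axis, pairwise disjoint and contained in $\operatorname{Re}\lambda>0$. The numbers $y_j$ may be zero or negative.

Let $\nu_j\sim\lambda$ be the square root of $(\lambda-x_j)^2+y_j$ off the segment which joins its roots. Let $\nu_0=\sqrt{\lambda+x_0}$ be the principal root, and $\nu=\nu_0\cdots\nu_g$. These functions are holomorphic on the complement $\Omega$ of the segments and of $(-\infty,-x_0]$. Subscripts $\pm$ denote boundary values on this half-line from above and below. We set
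\begin{align*}
dp&=\frac{b(\lambda)}{\nu}\,d\lambda,&dq&=\Big(c(\lambda)+\frac{i\nu_+(\lambda_0)}{2(\lambda-\lambda_0)}\Big)\frac{d\lambda}{\nu}.
\end{align*}
Here $b$ and $c$ are the polynomials of degree at most $g$ whose coefficients of $\lambda^g$ are $\frac\pi2$ and $\frac T4$, and for which the integrals of $dp$ and $dq$ over all circles $\partial O_j$ vanish.

These linear conditions have a unique solution. Indeed, suppose that $\deg\tilde b<g$ and that all these integrals of $\tilde b\,d\lambda/\nu$ vanish. Then $\tilde b(x_j)=0$ whenever $y_j=0$. After cancelling these factors we have a holomorphic differential on a smooth curve with vanishing $A$-periods, so $\tilde b=0$. Consequently $b$ and $c$ are real and depend analytically on the data. If $y_j=0$, then $dp$ and $dq$ coincide with the differentials of the data of genus $g-1$ obtained by omitting $(x_j,y_j)$.

Let $p$ and $q$ be the primitives on $\Omega$ which vanish at $-x_0$. Near $-x_0$ they are holomorphic multiples of $\nu_0$. Above $\lambda_0$ the function $q$ equals $\frac i2\log(\lambda-\lambda_0)$ plus a holomorphic function. Since $\nu_+=-\nu_-$, it follows that
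\begin{align}\label{eq:jumps}
p_++p_-&=0,&q_++q_-&=\begin{cases}0&\text{on }(\lambda_0,-x_0),\\-\pi&\text{on }(-\infty,\lambda_0).\end{cases}
\end{align}
This fixes the constant terms in the expansions
\begin{align}\label{eq:infinity}
p&=\pi k+O(k^{-1}),&q&=\tfrac T2k-\tfrac\pi2+O(k^{-1}).
\end{align}
The error terms are holomorphic at $k=\infty$ and depend analytically on the data.

\subsection{A smooth parametrisation at double points}
The following local description is the one used in~\cite[Sections~3.3 and~5]{HKS}. We need it for both integrals.

\begin{lemma}\label{lem:local}
For $j=1,\ldots,g$ there are real numbers $p_j,q_j$ and holomorphic functions $f_j,h_j$ on $O_j$ with
\begin{align*}
p&=p_j+f_j\nu_j,&q&=q_j+h_j\nu_j.
\end{align*}
They depend analytically on the data, also at $y_j=0$, where $p_j=p(x_j)$ and $q_j=q(x_j)$.
\end{lemma}
\begin{proof}
For $y_j\neq0$ the double cover of $O_j$ defined by $\nu_j$ is an annulus. On it $dp$ is holomorphic, anti-symmetric and without period. So $p$ is single-valued there, and its values on the two sheets have a constant sum $2p_j$. Hence $f_j=(p-p_j)/\nu_j$ is holomorphic on $O_j$. For $y_j=0$ the function $p$ itself is holomorphic on $O_j$, and $\nu_j=\lambda-x_j$. In both cases
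\[
p_j=\frac1{2\pi i}\oint_{\partial O_j}\frac{p\,d\lambda}{\nu_j},
\]
which is real and analytic in the data. Cauchy's formula gives the analyticity of $f_j$. The same argument applies to $q$.
\end{proof}

\subsection{The isoperiodic set}
For integers $n_j$ and $m_j$ we consider the $2g+2$ analytic equations
\begin{align}\label{eq:iso}
p(0)&=\pi,&q(0)&=0,&p_j&=\pi n_j,&q_j&=\pi m_j&&(j=1,\ldots,g).
\end{align}
The conditions on $p$ are the closing conditions of~\cite{GS}. The conditions on $q$ express~\eqref{eq:ulam}. The proof below is the usual uniqueness argument for Baker--Akhiezer functions~\cite{Kr}. A prime denotes the derivative with respect to $\lambda$.

\begin{theorem}\label{thm:data}
Let data with $0<T<2\pi$ and $y_1,\ldots,y_g>0$ solve~\eqref{eq:iso}. Then every solution of~\eqref{eq:ode} in $\calZ(a)$ is $2\pi$-periodic and satisfies
\begin{equation}\label{eq:monodromy}
\Psi(t+2\pi,t)=\cos p-\frac{\sin p}{\nu}\,\zeta(t).
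\end{equation}
If $|\kappa-1|<1$, then $\kappa$ is the curvature of a floating body of genus $g$ with the constants $T$ and $\ell$. Moreover, $p'(0)\ne0$ and $\delta=q'(0)/p'(0)$.
\end{theorem}
\begin{proof}
The four functions
\begin{align*}
&\cos p,&&\frac{\sin p}{\nu},&&\sqrt{1+\ell^2\lambda}\,\cos q,&&\sqrt{1+\ell^2\lambda}\,\frac{\sin q}{\nu}
\end{align*}
are entire in $\lambda$. Indeed, on $O_j$ they are holomorphic by Lemma~\ref{lem:local} and~\eqref{eq:iso}, and likewise near $-x_0$. By~\eqref{eq:jumps} they have no jump across the half-line, and near $\lambda_0$ they are bounded. So $e^{p\eta}$ and $W=\sqrt{1+\ell^2\lambda}\,e^{q\eta}$ are entire in $k$.

By~\eqref{eq:asymptotic} and~\eqref{eq:infinity} the entire function $\Psi(t+2\pi,t)e^{p\eta(t)}$ tends to $1$ at infinity. Liouville's theorem gives~\eqref{eq:monodromy}. This matrix commutes with $\zeta(t)$, so $\zeta$ is periodic. Furthermore $\Delta=2\cos p$ and $\Delta^2-4=-4a\,(\sin p/\nu)^2$. Hence the roots of odd order of $\Delta^2-4$ are the $2g+1$ simple roots of $a$.

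Now let $|\kappa-1|<1$, and let $\Gamma$ be the curve with curvature $\kappa$. At $k=0$ we have $\eta=\epsilon e_3$, where $\epsilon=H(0)/\nu(0)=\pm1$ does not depend on $t$. From $p(0)=\pi$ we get
\[
\Psi(2\pi,0)=-\big(1-\epsilon p'(0)k^2e_3+O(k^3)\big).
\]
At $k=0$ this gives $\int_0^{2\pi}\kappa\in2\pi+4\pi\Z$, so the integral equals $2\pi$. Thus $R(2\pi)=-R(0)$. Comparison with~\eqref{eq:taylor} shows that $\Gamma$ is closed, hence strictly convex, and that $A(0,2\pi)=2\epsilon p'(0)$.

By~\eqref{eq:asymptotic} and~\eqref{eq:infinity} the entire function $\Psi(t+T,t)W(t)$ is $O(k)$. Therefore
\[
D=\Phi(t+T,t)\,R(t)W(t)R(t)^{-1}
\]
is a polynomial in $k$ of degree at most one. Since $q(0)=0$, we have $W=1+k^2\big(\frac12\ell^2+\epsilon q'(0)e_3\big)+O(k^3)$. Now~\eqref{eq:taylor} yields
\begin{align*}
D&=1-\tfrac k2\big(\Gamma(t+T)-\Gamma(t)\big),&A(t,t+T)&=2\epsilon q'(0).
\end{align*}
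Finally, $\det D=\det W=1+\ell^2k^2$ is equation~\eqref{eq:ulam}.
\end{proof}

\section{Deformations of the spectral data}\label{sec:whitham}
\subsection{The Whitham flow}
We consider an analytic one-parameter family of solutions of~\eqref{eq:iso} with fixed integers. A dot denotes the derivative with respect to the parameter at fixed $\lambda$. The next lemma is the Whitham equation of the pair $(p,q)$; compare~\cite[Section~4]{CS} for the analogue on tori.

\begin{lemma}\label{lem:whitham}
Along every such family
\begin{equation}\label{eq:whitham}
\dot p\,q'-\dot q\,p'=-\frac{\pi\dot T}{4}\,\frac{\ell^2\lambda}{1+\ell^2\lambda}.
\end{equation}
\end{lemma}
\begin{proof}
Since $p_j$ and $q_j$ are constant, on $O_j$ the left-hand side equals
\begin{equation}\label{eq:local whitham}
(\dot f_jh_j'-\dot h_jf_j')\,\nu_j^2+(\dot f_jh_j-\dot h_jf_j)\,\nu_j\nu_j'+(f_jh_j'-h_jf_j')\,\nu_j\dot\nu_j .
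\end{equation}
This is holomorphic, because $\nu_j^2$ is a polynomial. The same computation applies near $-x_0$. By~\eqref{eq:jumps} all four derivatives change sign across the half-line, so the left-hand side has no jump there. At $\lambda_0$ it has at most a simple pole. By~\eqref{eq:infinity} it tends to $-\pi\dot T/4$ at infinity. It vanishes at $\lambda=0$, since $\dot p(0)=\dot q(0)=0$. These properties determine it.
\end{proof}

Differentiating~\eqref{eq:whitham} at $\lambda=0$ gives, wherever $p'(0)\ne0$,
\begin{equation}\label{eq:density}
\dot\delta=\frac{\pi\ell^2}{4\,p'(0)^2}\,\dot T\qquad\text{for}\qquad\delta=\frac{q'(0)}{p'(0)}.
\end{equation}

\begin{definition}
A branch of genus $g$ is an analytic family of solutions of~\eqref{eq:iso} with fixed discs and integers and with $y_1,\ldots,y_g>0$. It is parametrised by $T$ in an open subinterval of $(0,\pi)$, and the Jacobian of~\eqref{eq:iso} with respect to the other $2g+2$ variables is invertible along it.
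\end{definition}

For $g=0$ we find $p(0)=\pi\sqrt{x_0}$ and $q(0)=\frac T2\sqrt{x_0}-\arcsin(\ell\sqrt{x_0})$. So $x_0=1$, $\ell=\sin\frac T2$ with $T\in(0,\pi)$ is a branch. It describes the disc.

\subsection{Opening double points}
Suppose that at some time both $p$ and $q$ take values in $\pi\Z$ at a point $x>0$. Then we may add a double root of $a$ at $x$. This root is common to $a$ and the numerators of both differentials, and Lemma~\ref{lem:local} allows us to open it.

\begin{theorem}\label{thm:open}
Let a branch of genus $g$ and an open subinterval $I$ of its parameter interval be given. For every sufficiently large integer $n$ there exist $T_*\in I$ and an analytic family of solutions of~\eqref{eq:iso} of genus $g+1$ with $n_{g+1}=n$ and the following properties. It is parametrised by $y=y_{g+1}\in(-y_*,y_*)$. At $y=0$ it consists of the given data at $T_*$ and a double point. For $0<y<y_*$ it is a branch.
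\end{theorem}
\begin{proof}
We first locate the double point. The function $q'/p'$ is rational in $\lambda$, and it is not constant since it has a pole at $\lambda_0$. The coefficients of its expansion in powers of $1/\lambda$ are analytic in $T$. Take the first coefficient after the constant term which does not vanish identically, and pass to a compact interval $I'\subset I$ on which it has no root. Then
\begin{equation}\label{eq:wronskian}
p'\ne0\quad\text{and}\quad p'q''-q'p''\ne0\qquad\text{for all large }\lambda>0\text{ and all }T\in I'.
\end{equation}
For large $n$ the equation $p(x)=\pi n$ has by~\eqref{eq:infinity} a solution $x(T)=n^2+O(1)$, which is analytic in $T\in I'$. By Lemma~\ref{lem:whitham},
\[
\frac{d}{dT}\,q(x(T))=\frac{\dot q\,p'-\dot p\,q'}{p'}\Big|_{\lambda=x(T)}=\frac n2\big(1+o(1)\big)
\]
uniformly on $I'$. So for every large $n$ there is $T_*\in I'$ such that $q(x_*)\in\pi\Z$ at $x_*=x(T_*)$. We add a small disc $O_{g+1}$ around $x_*$ and put $(x_{g+1},y_{g+1})=(x_*,0)$. This gives a solution of~\eqref{eq:iso} of genus $g+1$.

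We claim that at this solution the Jacobian with respect to all variables except $y$ is invertible. On $y=0$ the system consists of the equations of genus $g$ together with $p(x_{g+1})=\pi n$ and $q(x_{g+1})=\pi m_{g+1}$. A vector in the kernel is therefore a multiple $s$ of the tangent of the given branch, combined with a variation $\xi$ of $x_{g+1}$. These obey
\[
s\,\dot p(x_*)+\xi\,p'(x_*)=0,\qquad s\,\dot q(x_*)+\xi\,q'(x_*)=0.
\]
The determinant is not zero by~\eqref{eq:whitham}, so $s=\xi=0$. The implicit function theorem now yields the family parametrised by $y$.

We apply Lemma~\ref{lem:whitham} to this new family, at $y=0$ and $\lambda=x_*$. For $j=g+1$ we have there
\begin{align*}
\nu_j^2&=\nu_j\nu_j'=0,&\nu_j\dot\nu_j&=\tfrac12,&(f_j,f_j',h_j,h_j')&=(p',\tfrac12p'',q',\tfrac12q'').
\end{align*}
So~\eqref{eq:local whitham} and~\eqref{eq:whitham} give
\[
(p'q''-q'p'')(x_*)=-\frac{\pi\ell^2x_*}{1+\ell^2x_*}\,\frac{dT}{dy}\Big|_{y=0}.
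\]
By~\eqref{eq:wronskian} we have $dT/dy\ne0$. The kernel of the full Jacobian is spanned by the tangent of the family. Hence the Jacobian with respect to all variables except $T$ is invertible at $y=0$, and thus for small $y$.
\end{proof}

\section{Floating bodies of every genus}\label{sec:genus}
\begin{theorem}\label{thm:main}
Let $0<\varepsilon<1$ and $d\geq0$, and let $\sigma$ denote either the density $\delta$ or the perimetral density $\rho$.
\begin{enumerate}
\item[(i)] For each $g\ge1$ there is an open dense set of $\sigma\in(0,1)$ which are attained by a real analytic floating body of genus $g$ with $\|\kappa-1\|_{C^d}\le\varepsilon$. For $g\ge2$ this body can be chosen with trivial symmetry group.
\item[(ii)] There is a dense $G_\delta$ set of $\sigma\in(0,1)$ which are attained by a smooth floating body of infinite genus with $\|\kappa-1\|_{C^d}\le\varepsilon$.
\end{enumerate}
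All these bodies are strictly convex.
\end{theorem}
\begin{proof}
By symmetry it suffices to consider $\sigma\in(0,\frac12)$. On a branch with $\calN_d(a)<\varepsilon$, Theorem~\ref{thm:data} provides floating bodies, and $\sigma$ is a coordinate by~\eqref{eq:density}. We call the range of $\sigma$ the interval of the branch. We shall attach to our branches finitely many conditions of two kinds:
\begin{enumerate}
\item[(a)] $\calN_r(a)<C$ for given $r$ and $C$.
\item[(b)] The root $x_j+i\sqrt{y_j}$ lies in the interior of a given closed disc $O_j^+\subset O_j$ in the open upper half-plane, and $|\Delta^2-4|>\varepsilon_j$ on $\partial O_j^+$ for a given $\varepsilon_j>0$.
\end{enumerate}
Suppose that such a condition holds at a point of a branch. Then it holds nearby. It also holds for small $y>0$ on any branch which issues from this point by Theorem~\ref{thm:open}. For~(a) this is Lemma~\ref{lem:level}(ii). For~(b) it follows from the continuous dependence of $\Delta=2\cos p$ on the data, first on $\partial O_j$ and then on $O_j$ by the maximum principle.

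We define families $\calB_g$ of branches of genus $g$ inductively. The family $\calB_0$ consists of the branch of the disc with the condition $\calN_d(a)<\varepsilon$. A \emph{successor} of $B\in\calB_g$ is a branch of genus $g+1$ with these properties:
\begin{itemize}
\item Its interval lies in that of $B$, and it has the discs, integers and conditions of $B$.
\item It carries in addition a condition~(a) with $r=g+1$ and a condition~(b) with $j=g+1$.
\item If $g=1$, then $n_2$ is coprime to $n_1$.
\end{itemize}
Every open subinterval of the interval of $B$ contains the interval of a successor. To see this, apply Theorem~\ref{thm:open} and pick a point with small $y>0$ on the new branch. Choose the two additional conditions such that they hold at this point, and restrict to a neighbourhood. Let $\calB_{g+1}$ be a maximal family of successors of members of $\calB_g$ with pairwise disjoint intervals. By induction the union $V_g$ of the intervals of $\calB_g$ is open and dense in $(0,\frac12)$. Lemma~\ref{lem:level}(i) and Theorem~\ref{thm:data} now give the first statement of~(i).

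Next let $g\ge2$. By~\eqref{eq:monodromy} a solution in $\calZ(a)$ is determined by its curvature $\kappa$. A rotational symmetry would give $\kappa$, and hence $\zeta$ and $S$, a period $2\pi/N$ with $N\ge2$. By~\eqref{eq:asymptotic} the matrix $\Psi(2\pi/N,0)$ is then conjugate to $e^{-ze_1}$ with $z=\pi k/N+O(k^{-1})$. Taking the $N$-th power shows that $z=p/N$. Thus $\cos(p/N)$ is entire in $\lambda$. By Lemma~\ref{lem:local} this forces $\sin(\pi n_j/N)=0$ for all $j$, which contradicts $\gcd(n_1,n_2)=1$.

A reflection would give $\kappa(2t_0-t)=\kappa(t)$ for some $t_0$. Then $(F,-G,H)(2t_0-t)$ is a solution with the same curvature, so $G=0$ at $t_0$. By Lemma~\ref{lem:level}(i) only finitely many closed orbits contain such a point, and they do not fill $\calZ(a)$ for $g\geq2$. Any other orbit yields, after a possible change of sign of $\kappa$, a body without symmetries.

For~(ii) let $\sigma\in\bigcap_gV_g$. Since the intervals in each family are disjoint, $\sigma$ lies in the intervals of a unique chain of successors. We obtain floating bodies of all genera $g$ with this value of $\sigma$. By the inherited conditions~(a) their curvatures $\kappa_g$ are bounded in every $C^r$. A subsequence of $(\kappa_g,T_g,\ell_g)$ converges, with $\kappa_g$ converging in $C^\infty$. The limit is a smooth floating body with the same $\sigma$ and with $\|\kappa-1\|_{C^d}\le\varepsilon$. Along the subsequence the functions $\Delta_g$ converge locally uniformly to the function $\Delta$ of the limit.

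For $g\ge j$ the function $\Delta_g^2-4$ has exactly one root of odd order in $O_j^+$. So it has an odd number of roots there, counted with multiplicity. By~(b) and the argument principle the same holds for $\Delta^2-4$. Hence each of the disjoint discs $O_j^+$ contains a root of odd order, and the genus is infinite.
\end{proof}

By Lemma~\ref{lem:rational}, the bodies in~(ii) with $\rho\ne\frac12$ have irrational perimetral density.

\section{Densities at which only the disc floats}\label{sec:rigid}
On the branch of the disc the double points of Theorem~\ref{thm:open} occur at the roots of
\[
D_n(T)=n\sin\tfrac T2\cos\tfrac{nT}2-\cos\tfrac T2\sin\tfrac{nT}2 .
\]
We now show that for small $T$ all non-circular floating bodies lie close to these resonances, and not only those near the disc. Let
\[
E=\big\{T>0\ \big|\ |D_n(T)|\ge T/\sqrt n\ \text{ for all integers }n\ge2\pi/T\big\}.
\]
In this section $C$ and $c$ denote positive absolute constants, and $T$ is small.

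\begin{lemma}\label{lem:measure}
For small $s>0$ the set $(0,s)\setminus E$ has measure at most $Cs^{3/2}$.
\end{lemma}
\begin{proof}
It suffices to treat $[s,2s]$. Let $B_n$ be the set of $T\in[s,2s]$ with $nT\ge2\pi$ and $|D_n(T)|<T/\sqrt n$. It is empty unless $n\ge\pi/s$. On $B_n$ we have $n\sin\frac T2\ge3$ and $|D_n|\le\frac12$, and hence $|\cos\frac{nT}2|\le\frac12$. Since
\[
\frac{dD_n}{dT}=\tfrac12(1-n^2)\sin\tfrac T2\sin\tfrac{nT}2,
\]
the modulus of this derivative is at least $cn^2s$ on $B_n$. Moreover, $[s,2s]$ consists of at most $Cns$ intervals on which $D_n$ is monotone. Each of them meets $B_n$ in a set of measure at most $Cn^{-5/2}$. Summing $Csn^{-3/2}$ over $n\ge\pi/s$ gives the claim.
\end{proof}

\begin{lemma}\label{lem:bound}
Every floating body with small $T$ satisfies $\ell\ge T/4$ and $0\le\kappa\le C$.
\end{lemma}
\begin{proof}
With $J=[t-\frac T2,t+\frac T2]$ we have for every $t$
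\begin{equation}\label{eq:defect}
T^2-4\ell^2=\iint_{J\times J}2\sin^2\frac{\varphi(v)-\varphi(u)}2\,du\,dv .
\end{equation}
The mean of $\alpha$ is $\frac T2$, so $\alpha(t_0)=\frac T2$ for some $t_0$. Evaluating~\eqref{eq:defect} there gives $T^2-4\ell^2\le\frac12T^4$, and thus $\ell\ge T/4$.

From~\eqref{eq:delay} and $\kappa\ge0$ we get $\kappa(t\pm\frac T2)\le8\alpha(t)/T$ and $|\partial_t\alpha|\le4\alpha/T$. By Gronwall's inequality $\kappa\le C\alpha(t)/T$ on $J$. So $\varphi$ increases by at most $\frac12\alpha(t)$ on an initial piece of $J$ of length $cT$, and likewise on a final piece. Its total increase on $J$ is $2\alpha(t)$. If $\alpha(t)\le1$, then~\eqref{eq:defect} gives $cT^2\alpha(t)^2\le\frac12T^4$, that is $\alpha(t)\le CT$. Since $\alpha$ is continuous and $\alpha(t_0)=\frac T2$, this bound holds for all $t$ once $CT<1$. Hence $\kappa\le C$.
\end{proof}

\begin{theorem}\label{thm:rigid}
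If $T\in E$ is sufficiently small, then the disc is the only floating body with perimetral density $T/2\pi$. Consequently, the set of perimetral densities at which only the disc floats is nowhere dense in $(0,1)$, and it contains all of $(0,s)$ except for a set of measure $O(s^{3/2})$.
\end{theorem}
\begin{proof}
The second statement follows from the first, Lemma~\ref{lem:measure} and Theorem~\ref{thm:main}(i).

Write $\varphi=t+\psi$ and $\alpha=\frac T2+\beta$. Let $\|\cdot\|$ be the normalised $L^2$ norm on $\R/2\pi\Z$, let subscripts denote Fourier coefficients, and put $M=\max|\beta|$. We have $\beta_n=i\sin(\frac{nT}2)\psi_n$. By Lemma~\ref{lem:bound} we have $M\le CT$ and $|\partial_t\beta|\le C$. The latter implies $M^3\le C\|\beta\|^2$. The remainder
\[
w=\sin(\tfrac T2+\beta)-\sin\tfrac T2-\beta\cos\tfrac T2
\]
obeys $|w|\le CT\beta^2$. Equation~\eqref{eq:delay} becomes
\begin{align}\label{eq:fourier}
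\ell&=\sin\tfrac T2+w_0,&i\ell n\cos(\tfrac{nT}2)\,\psi_n&=\cos(\tfrac T2)\,\beta_n+w_n\quad(n\ne0).
\end{align}
We assume that $\beta\ne0$ and estimate its Fourier coefficients in three ranges.

\emph{Low frequencies.} By~\eqref{eq:theta} the chord has direction $\theta$. This means
\begin{align*}
\int_{-T/2}^{T/2}\sin\big(u+\chi(t,u)\big)\,du&=0,&\chi(t,u)&=\psi(t+u)-\tfrac12\big(\psi(t-\tfrac T2)+\psi(t+\tfrac T2)\big).
\end{align*}
Here $|\chi|\le CT$. The $n$-th Fourier coefficient of $\chi(\cdot,u)$ is $(e^{inu}-\cos\frac{nT}2)\psi_n$, whose modulus is at most $\min(2,|n|T)|\psi_n|$. By~\eqref{eq:fourier},
\[
|\psi_n|\le|\sin(\tfrac{nT}2)\psi_n|+|\cos(\tfrac{nT}2)\psi_n|\le|\beta_n|+\frac{C(|\beta_n|+|w_n|)}{|n|T}\qquad(n\neq0).
\]
Hence $\|\chi(\cdot,u)\|\le C\|\beta\|$ for $|u|\le\frac T2$. Since $|\sin(u+\chi)-\sin u-\chi\cos u|\le CT^2|\chi|$, the function $v=\int\chi(\cdot,u)\cos u\,du$ satisfies $\|v\|\le CT^3\|\beta\|$. Its coefficients are $v_n=\mu_n\psi_n$, where for $1\le|n|\le2\pi/T$
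\[
\mu_n=\int_{-T/2}^{T/2}\cos u\,\big(\cos nu-\cos\tfrac{nT}2\big)\,du\ge cn^2T^3 .
\]
In this range $|\beta_n|\le\frac12|n|T|\psi_n|\le C|v_n|/T^2$. As $\beta_0=0$, the frequencies $|n|\le2\pi/T$ contribute at most $CT\|\beta\|$ to $\|\beta\|$.

\emph{High frequencies.} The frequencies $|n|>N$ contribute at most $\|\partial_t\beta\|/N\le C/N$. We choose $N=4C/\|\beta\|$ with this constant $C$. The contribution is then at most $\frac14\|\beta\|$, and $N$ is bounded by a constant multiple of $M^{-3/2}$.

\emph{Intermediate frequencies.} The two equations~\eqref{eq:fourier} combine to
\[
iD_n(T)\,\psi_n=w_n-\frac{w_0}{\ell}\big(\cos(\tfrac T2)\beta_n+w_n\big).
\]
We have $\|w\|\le CTM\|\beta\|$ and $|w_0|/\ell\le CM^2\le CTM$. So the right-hand side has $\ell^2$ norm at most $CTM\|\beta\|$. Since $T\in E$ and $|\beta_n|\le|\psi_n|$, the frequencies $2\pi/T<|n|\le N$ contribute at most
\[
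C\sqrt N\,M\|\beta\|\le CM^{1/4}\|\beta\|\le CT^{1/4}\|\beta\| .
\]

Altogether $\|\beta\|\le(\frac14+CT^{1/4})\|\beta\|$, which is impossible for small $T$. Thus $\beta=0$ and $w=0$. Then $\sin(\frac{nT}2)\psi_n=0$, and by~\eqref{eq:fourier} also $\cos(\frac{nT}2)\psi_n=0$ for all $n\ne0$. So $\psi$ is constant, and the body is a disc.
\end{proof}

\begin{remark}
Theorem~\ref{thm:main} holds for both notions of density, whereas we have proved Theorem~\ref{thm:rigid} for the perimetral density only. The two theorems describe the set of rigid densities in terms of category and measure. They do not decide every individual value of $\rho$.
\end{remark}

\begin{thebibliography}{BLPT}
\bibitem[AKZ]{AKZ} O.~Asipchuk, M.~Kosmakov and P.~Zatitskii, \emph{Rigidity in the planar Ulam floating body problem with perimetral density $1/6$}, preprint.
\bibitem[Au]{Au} H.~Auerbach, \emph{Sur un probl\`eme de M.~Ulam concernant l'\'equilibre des corps flottants}, Studia Math. 7 (1938).
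\bibitem[BBT]{BBT} M.~Bialy, G.~Bor and S.~Tabachnikov, \emph{Self-B\"acklund curves in centroaffine geometry and Lam\'e's equation}, Comm. Amer. Math. Soc. 2 (2022).
\bibitem[BLPT]{BLPT} G.~Bor, M.~Levi, R.~Perline and S.~Tabachnikov, \emph{Tire tracks and integrable curve evolution}, Int. Math. Res. Not. (2020).
\bibitem[BMO]{BMO} J.~Bracho, L.~Montejano and D.~Oliveros, \emph{Carousels, Zindler curves and the floating body problem}, Period. Math. Hungar. 49 (2004).
\bibitem[CI]{CI} A.~Calini and T.~Ivey, \emph{Finite-gap solutions of the vortex filament equation: isoperiodic deformations}, J. Nonlinear Sci. 17 (2007).
\bibitem[CS]{CS} E.~Carberry and M.~U.~Schmidt, \emph{The prevalence of tori amongst constant mean curvature planes in $\R^3$}, arXiv:1407.7986.
\bibitem[EKT]{EKT} N.~Ercolani, H.~Kn\"orrer and E.~Trubowitz, \emph{Hyperelliptic curves that generate constant mean curvature tori in $\R^3$}, in: Integrable Systems, Progr. Math. 115, Birkh\"auser, 1993.
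\bibitem[GS]{GS} P.~G.~Grinevich and M.~U.~Schmidt, \emph{Closed curves in $\R^3$: a characterization in terms of curvature and torsion, the Hasimoto map and periodic solutions of the filament equation}, preprint, 1997.
\bibitem[HKS]{HKS} L.~Hauswirth, M.~Kilian and M.~U.~Schmidt, \emph{Singularities of Whitham flows for hyperelliptic spectral curves}, arXiv preprint, 2017.
\bibitem[Ja]{Ja} C.~Jaggy, \emph{On the classification of constant mean curvature tori in $\R^3$}, Comment. Math. Helv. 69 (1994).
\bibitem[Kr]{Kr} I.~M.~Krichever, \emph{Methods of algebraic geometry in the theory of non-linear equations}, Russian Math. Surveys 32 (1977).
\bibitem[Ma]{Ma} R.~D.~Mauldin (ed.), \emph{The Scottish Book}, Birkh\"auser, 1981.
\bibitem[Ry]{Ry} D.~Ryabogin, \emph{A negative answer to Ulam's Problem 19 from the Scottish Book}, Ann. of Math. 195 (2022).
\bibitem[Ta]{Ta} S.~Tabachnikov, \emph{Tire track geometry: variations on a theme}, Israel J. Math. 151 (2006).
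\bibitem[Va]{Va} P.~L.~V\'arkonyi, \emph{Floating body problems in two dimensions}, Stud. Appl. Math. 122 (2009).
\bibitem[VS]{VS} A.~P.~Veselov and A.~B.~Shabat, \emph{Dressing chains and the spectral theory of the Schr\"odinger operator}, Funct. Anal. Appl. 27 (1993).
\bibitem[We1]{We1} F.~Wegner, \emph{Floating bodies of equilibrium}, Stud. Appl. Math. 111 (2003).
\bibitem[We2]{We2} F.~Wegner, \emph{Floating bodies of equilibrium in 2D, the tire track problem and electrons in a parabolic magnetic field}, preprint, 2007.
\end{thebibliography}
\end{document}
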